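# Convergence to pulsating fronts in multidimensional periodic media

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study periodic reaction-diffusion-advection equations in $\mathbb R^N$ of bistable, ignition or pushed monostable type. We prove that an invading solution with compactly supported datum converges locally to a pulsating front in every direction in which the spreading shape has a tangent plane. This answers a question of Guo, Hamel and Rossi. At corners we construct non-planar limits under a geometric condition. We also treat unbounded initial supports, and obtain the Hamel–Rossi conjecture on asymptotic one-dimensional symmetry for these reaction terms.

## 1. Introduction

### Setting

Consider
$$\partial_tu=\mathcal Au+f(x,u),\qquad \mathcal Au=\operatorname{div}(A(x)\nabla u)+q(x)\cdot\nabla u,\qquad x\in\mathbb R^N, \tag{1}$$
with $\mathbb Z^N$-periodic coefficients. The matrix $A\in C^{1,\alpha}$ is symmetric and positive definite. The field $q\in C^1$ is divergence free with zero mean. Both $f(x,s)$ and $\partial_sf$ belong to $C^{0,\alpha}(\mathbb R^N\times[0,1])$, and $f(x,0)=f(x,1)=0$. All solutions take values in $[0,1]$. A solution is *invading* if it tends to $1$ locally uniformly as $t\to\infty$.

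A *pulsating front* with direction $e\in\mathbb S^{N-1}$ and speed $c$ is an entire solution $V(x,x\cdot e-ct)$, where $V$ is periodic in its first variable and $V(\cdot,-\infty)=1$, $V(\cdot,+\infty)=0$ uniformly. We always assume one of the following.

**(B)** For some $\delta\in(0,\frac12)$, each $f(x,\cdot)$ is nonincreasing on $[0,\delta]$ and decreasing on $[1-\delta,1]$. In each direction $e$ there is a pulsating front $\phi_e$ with speed $c^*(e)>0$.

**(P)** The coefficients are smooth, $f>0$ for $0<s<1$, and $\partial_sf(x,0)>0>\partial_sf(x,1)$. In each direction $e$, the front $\phi_e$ of minimal speed $c^*(e)$ is *pushed*: $c^*(e)>\inf_{\lambda>0}\omega_0(\lambda e)/\lambda$. Here $\omega_0(\xi)$ is the number for which the linearization at $0$ has a solution $e^{\omega_0(\xi)t-\xi\cdot x}\varphi(x)$ with $\varphi>0$ periodic.

Hypothesis (B) is exactly that of [GHR1]. It covers the ignition and bistable cases.

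Put
$$\Sigma=\Big\{\frac e{c^*(e)}:e\in\mathbb S^{N-1}\Big\},\qquad G(x)=\max_{p\in\Sigma}p\cdot x,\qquad W=\{G<1\}.$$
For $z\in\partial W$, put
$$\Sigma_z=\{p\in\Sigma:p\cdot z=1\},\qquad G_z(x)=\max_{p\in\Sigma_z}p\cdot x=\lim_{r\to\infty}\big(G(x+rz)-r\big).$$
The subdifferential of $G$ at $z$ is the convex hull of $\Sigma_z$. Thus $\partial W$ has a tangent plane at $z$ with outer normal $\nu$ exactly when $\Sigma_z=\{\nu/c^*(\nu)\}$.

Let $\Omega(u)$ be the set of locally uniform limits of $u(t_n,x_n+\cdot)$ with $t_n\to\infty$ and $x_n\in\mathbb R^N$. Let $\Omega_e(u)$ be the subset obtained when $x_n/|x_n|\to e$.

### Previous results

For compactly supported invading solutions, the invaded region is $tW$ up to $o(t)$ [FG, W, R1]. Guo, Hamel and Rossi [GHR1] call the local convergence to pulsating fronts a fundamental open problem. Under (B), they prove that fronts appear along *some* sequences: $\Omega_{z/|z|}(u)$ contains the profiles of $\phi_e$ whenever $e/c^*(e)\in\Sigma_z$. They ask whether
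$$\Omega(u)=\{\phi_e(t,\cdot+y):t\in\mathbb R,\ y\in\mathbb R^N,\ e\in\mathbb S^{N-1}\}\cup\{0,1\} \tag{2}$$
when $\partial W$ is everywhere differentiable. The 2026 survey [R2] repeats the question and records that (2) is known only for homogeneous media or for $N=1$. The authors of [GHR1] also conjecture that $\Lambda$-shaped profiles appear when $W$ has corners.

For unbounded initial supports, the level sets are located up to $o(t)$ in [GHR2]. For the homogeneous Fisher–KPP equation, Hamel and Rossi [HR] prove that all limit profiles are one-dimensional if the support is convex, or more generally satisfies an opening condition. They conjecture the same for general reactions.

### New results

A *limit of $u$ along $(t_n,x_n)$*, where $t_n\to\infty$ and $x_n\in\mathbb Z^N$, is a locally uniform limit $v$ of $u(t_n+\cdot,x_n+\cdot)$. It is an entire solution of (1). It is *nontrivial* if $v\not\equiv0$ and $v\not\equiv1$.

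**Theorem 1.** *Let $u$ be invading with compactly supported datum, and let $v$ be a nontrivial limit along $(t_n,x_n)$. Then $G(x_n)/t_n\to1$. If $x_n/t_n\to z$, then*
$$v(t+\sigma,x+k)\ge v(t,x)\qquad\text{for all }k\in\mathbb Z^N,\ \sigma\ge G_z(k). \tag{3}$$
*If $\partial W$ has a tangent plane at $z$ with outer normal $\nu$, then $v$ is a time shift of $\phi_\nu$, and*
$$\Omega_{z/|z|}(u)=\{\phi_\nu(t,\cdot+y):t\in\mathbb R,\ y\in\mathbb R^N\}\cup\{0,1\}.$$
*In particular, (2) holds if $\partial W$ is everywhere differentiable.*

**Theorem 2.** *Let $u$ be as in Theorem 1, and let $z\in\partial W$.*

*(a) If $\Sigma_z$ is not convex, then $\Omega_{z/|z|}(u)$ contains a function outside the right-hand side of (2).*

*(b) If $\Sigma_z$ consists of two points $p_0,p_1$, there is a $\Lambda$-shaped limit $v$ with $x_n/t_n\to z$. Precisely, $v$ tends uniformly to $1$ as $t-\tau_v(x)\to+\infty$ and to $0$ as $t-\tau_v(x)\to-\infty$, for a function*
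$$\tau_v(x)=\max(p_0\cdot x,\ p_1\cdot x)+o(|x|).$$

Case (a) occurs whenever some plane $\{x\cdot e=c^*(e)\}$ misses $\overline W$, as happens in examples from [DG, GR]. Indeed, if $z$ maximizes $x\cdot e$ on $\overline W$, then $e/(z\cdot e)$ is a subgradient of $G$ at $z$ that is not in $\Sigma$.

Call a nonempty closed set $U$ *asymptotically convex* if for each $\kappa>0$ there is $C_\kappa\ge0$ with
$$d\big((1-\varepsilon)x+\varepsilon y,\ U\big)\le\kappa\varepsilon|x-y|+C_\kappa\qquad(x,y\in U,\ 0\le\varepsilon\le1). \tag{4}$$
We consider solutions with the following property.

**(I)** For some asymptotically convex $U$ and some $R>0$, the datum $u_0$ vanishes outside $U+B_R$, and $u(t,\cdot)\to1$ uniformly on $U$.

**Theorem 3.** *If (I) holds and $\partial W$ is everywhere differentiable, then every nontrivial limit of $u$ is a time shift of some $\phi_e$.*

Section 5 deduces the conjecture of [HR] for reactions of type (B) or (P). Pulled fronts are not treated here.

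### Method and credit

The starting point is the key idea of Guo [G]. A pushed front decays at the faster of two possible exponential rates, so an intermediate exponential is a strict supersolution that dominates its tail. Guo uses this for the stability of one front, with one unbounded space variable. We combine such exponentials over all directions into one barrier, which gives a comparison principle for limits of unknown shape.

The main new step is Proposition 4.1. It compares $u$ with a dilation of itself, although (1) has no scaling symmetry. Comparison with dilations is classical for homogeneous equations [BC]. We also use doubling of variables [CL], the sliding method [BN], and limits at first contact points as in [R1].

## 2. Tools

We write $X=(t,x)$, and $\lfloor x\rfloor\in\mathbb Z^N$ for the integer part. By parabolic estimates, $\partial_tu$ is bounded for $t\ge1$, and translates are compact in $C^{1,2}_{\rm loc}$. We pass to subsequences freely. Two ordered entire solutions that touch are equal, by the strong maximum principle and forward uniqueness.

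We quote three results.

* **(Q1)** The speed $c^*$ is positive and continuous. The front with direction $e$ and speed $c^*(e)$ is unique up to time shifts, and $\partial_t\phi_e>0$. See [GHR1, Prop. 2.2] for (B), and [BH], [AG], [G, Thm 1.5] for (P).
* **(Q2)** We have $\phi_e\le Ce^{-\lambda_+(x\cdot e-c^*(e)t)}$ for some $\lambda_+=\lambda_+(e)>0$. For (B), see [GHR1, Prop. 2.2]. For (P), $\lambda_+$ is the larger of the two roots of the convex function $\omega_0(\lambda e)-\lambda c^*(e)$ [G, Thm 1.2].
* **(Q3)** There are $\theta\in(0,1)$ and $\rho_0>0$ such that the solution $\underline u$ with datum $\theta\mathbf 1_{B_{\rho_0}}$ satisfies $\min_{x\in tF}\underline u(t,x)\to1$ for every compact $F\subset W$. See [R1] and [GHR1, §§1.2, 2.1].

### Intermediate exponentials

For a smooth periodic $\zeta\ge0$, let $\mathcal L=\partial_t-\mathcal A-\zeta$. Periodic principal eigenfunctions give solutions of $\mathcal LE_\xi=0$ of the form
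$$E_\xi=e^{\omega(\xi)t-\xi\cdot x}\varphi_\xi(x),\qquad \min\varphi_\xi=1.$$
Dividing the equation by $E_\xi$ and integrating over a cell gives
$$\omega(\xi)=\int_{[0,1]^N}\Big(A(\nabla\log\varphi_\xi-\xi)\cdot(\nabla\log\varphi_\xi-\xi)+\zeta\Big)\ge0.$$

In case (B), take $\zeta=0$. Then $\omega(\xi)=O(|\xi|^2)$ as $\xi\to0$, since $\nabla\log\varphi_\xi$ depends smoothly on $\xi$ and vanishes at $\xi=0$.

In case (P), take $\zeta=\partial_sf(\cdot,0)+\beta_0$, so that $\omega=\omega_0+\beta_0$. By continuity and compactness, we can fix $\beta_0>0$ such that every $e$ admits a $\lambda>0$ with $\omega(\lambda e)<\lambda c^*(e)$. Any such $\lambda$ is less than $\lambda_+$.

In both cases, (Q2) and $\phi_e\le1$ show that for each $e$ there is $\lambda>0$ with
$$\omega(\lambda e)<\lambda c^*(e),\qquad \phi_e\le Ce^{-\lambda(x\cdot e-c^*(e)t)}. \tag{5}$$
Fix $\delta\in(0,\frac12)$ such that $\partial_sf\le\zeta$ for $s\in[0,\delta]\cup[1-\delta,1]$. From now on the two cases are treated together.

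Define the truncation
$$[s]=\min\{\max\{s,\delta\},1-\delta\},$$
and let $\ell=\sup|\partial_sf|$. Then
$$f(x,b)-f(x,a)\le\zeta(x)(b-a)+\ell([b]-[a])\qquad(0\le a\le b\le1). \tag{6}$$
So for two solutions $u,\tilde u$, the function $w=(u-\tilde u)^+$ satisfies
$$\mathcal Lw\le\ell\,([u]-[\tilde u])^+\le\ell w\qquad\text{on }\{w>0\}. \tag{7}$$
This suffices for comparison with nonnegative supersolutions. Comparing with $e^{\ell t}\sum_\xi e^{\xi\cdot x_0-r/\sqrt N}E_\xi$, summed over the $2N$ signed coordinate vectors, gives
$$u_0\le\tilde u_0\text{ on }B_r(x_0)\quad\Longrightarrow\quad u(t,x_0)\le\tilde u(t,x_0)+Ce^{Ct-r/\sqrt N}. \tag{8}$$

**Lemma 2.1 (barrier).** *There are $\Gamma>1$, $\mu>0$ and a finite sum $h=e^{\mu t}\sum_iE_{\xi_i}$ such that, for each $M\ge0$ and some $c_M>0$,*
$$h(X)\ge c_Me^{\mu|X|}\qquad\text{on }D_M:=\{0\le-t\le\Gamma G(-x)+M\}.$$

*Proof.* Let $X\ne0$ satisfy $0\le-t\le G(-x)$. Choose $e$ with $-x\cdot e=c^*(e)G(-x)$, and let $\xi=\lambda e$ with $\lambda$ from (5). Then
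$$\omega(\xi)t-\xi\cdot x\ge(\lambda c^*(e)-\omega(\xi))\,G(-x)>0.$$
By compactness and homogeneity, there are finitely many $\xi_i$, and $\mu>0$, $\Gamma>1$, such that $\max_i(\omega(\xi_i)t-\xi_i\cdot x)\ge2\mu|X|$ on $D_0$. Every point of $D_M$ lies within distance $M$ of $D_0$, and the claim follows. ∎

We have $\mathcal Lh=\mu h$ and $\mathcal L(e^{-\mu t}h)=0$. Hence, if $w$ is bounded, $w(s,\cdot)\le ah(s,\cdot)$, and $\mathcal Lw\le\beta h$ on $\{w>0\}$ for times in $(s,t]$, where $a,\beta\ge0$, then
$$w(t,\cdot)\le\big(\beta/\mu+ae^{-\mu(t-s)}\big)h(t,\cdot). \tag{9}$$

Let $H(p)=|p|c^*(p/|p|)$ and $H(0)=0$, so that $\Sigma=\{H=1\}$. The next lemma is a variant of one in [R1].

**Lemma 2.2.** *If an entire solution $v$ tends to $1$ uniformly as $t-p\cdot x\to+\infty$, and $H(p)>1$, then $v\equiv1$.*

*Proof.* Let $e=p/|p|$ and $c=1/|p|<c^*(e)$. Let $\phi$ be any time shift of $\phi_e$. For some $M$, we have $v\ge1-\delta$ when $x\cdot e\le ct-M$, and $\phi\le\delta$ when $x\cdot e\ge c^*(e)t+M$. For very negative $t$ these sets cover $\mathbb R^N$, so $[\phi]\le[v]$. At those times $w=(\phi-v)^+$ is a subsolution of $\mathcal L$, by (7).

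By (5), $w\le Ce^{\beta t}E_{\lambda e}$ with $\beta>0$. Comparison from time $s$ gives $w\le Ce^{\beta s}E_{\lambda e}$. Letting $s\to-\infty$ gives $\phi\le v$ for very negative times, hence always. The shift was arbitrary, so $v\equiv1$. ∎

## 3. The transition zone has bounded width

Throughout Sections 3–5, $u$ satisfies (I). Compactly supported invading solutions correspond to $U=\{0\}$.

Let $\rho=\rho_0+\sqrt N$, and define the *arrival time*
$$\tau(x)=\min\{t\ge1:u(t,\cdot)\ge\theta\text{ on }B_\rho(x)\}.$$
By (I) and the strong maximum principle, every limit along points at bounded distance from $U$ equals $1$. So $\tau$ is bounded on $U$. Comparison with lattice translates of $\underline u$ shows that $\tau$ is finite and that, for each $\eta>0$,
$$u(t,x)\to1\quad\text{uniformly as }t-\tau(x)\to+\infty, \tag{10}$$
$$\tau(x')\le\tau(x)+(1+\eta)G(x'-x)+C(\eta). \tag{11}$$
In particular, there is $L>0$ with
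$$|\tau(x)-\tau(x')|\le L|x-x'|+C,\qquad\tau(x)\le L\,d(x,U)+C. \tag{12}$$
Let
$$S=\{(t,x):t>0,\ u(t,x)\ge\delta\}\cup\big(\{0\}\times(U+B_R)\big).$$
By (8) and (12),
$$d(x,U)+\tau(x)\le C(1+t)\qquad\text{on }S. \tag{13}$$

Call $X_0=(t_0,x_0)\in(0,\infty)\times\mathbb Z^N$ *$M$-exposed* if $S\cap\{t\le t_0\}\subset X_0+D_M$.

**Lemma 3.1.** *If $X_0$ is $M$-exposed, then $u(X_0+\cdot)\le C(M)h$ for $-t_0<t\le0$. A limit $v$ along $M$-exposed points, with $M$ fixed, has the following property.*

**(CP)** *If $\tilde v$ is an entire solution and $[\tilde v]\ge[v]$ for all sufficiently negative times, then $\tilde v\ge v$ everywhere.*

*Proof.* By (6), $\mathcal Lu\le\ell\mathbf 1_S$. After translation by $X_0$, this source and the initial datum are supported in $D_M$, where $h\ge c_M$. So (9) gives the first claim.

It follows that $w=(v-\tilde v)^+\le Ch$ for $t\le0$. By (7) and (9), $w(t,\cdot)\le Ce^{-\mu(t-s)}h(t,\cdot)$ when $s<t$ and $t$ is sufficiently negative. Let $s\to-\infty$, and then apply the usual comparison principle. ∎

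**Proposition 3.2.** *There is $C$ such that $\tau(y)\le t+C$ for all $(t,y)\in S$.*

*Proof.* Suppose not. On $S\times\mathbb R^N$ consider
$$\Phi_n(t,y,x)=\tau(x)-t-\kappa_nt^2-\frac{|x-y|^2}{2n}.$$
By (12), $\Phi_n\le\tau(y)+Cn-t-\kappa_nt^2$, which is bounded above by (13) when $\kappa_n>0$. Choose $\kappa_n\in(0,1/n)$ so small that $\sup\Phi_n>n^2+1$. Choose $(t_n,y_n,x_n)$ at which $\Phi_n$ is within $1$ of its supremum. Then
$$\tau(y_n)-t_n-\kappa_nt_n^2\to\infty,\qquad\tau(x_n)\to\infty. \tag{14}$$
By (13), $t_n\to\infty$ and $\kappa_nt_n$ is bounded. We may assume $1+2\kappa_nt_n\to a\ge1$. Put $p_n=(x_n-y_n)/n$.

*Varying $x$.* We have
$$\tau(x_n+x)\le\tau(x_n)+p_n\cdot x+\frac{|x|^2}{2n}+1.$$
By (12), $p_n$ is bounded, so we may assume $p_n\to p$. A limit along $(\tau(x_n),\lfloor x_n\rfloor)$ tends to $1$ as $t-p\cdot x\to\infty$, by (10). It is not identically $1$, by the definition of $\tau$. Lemma 2.2 gives $H(p)\le1$.

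*Varying all variables.* Let $(t_n+t,y_n+y)\in S$ with $t\le0$. Evaluating $\Phi_n$ at $(t_n+t,y_n+y,x_n+y)$ and using (11) gives
$$-t\le\tau(x_n)-\tau(x_n+y)+1\le\Gamma G(-y)+C.$$
So the points $(t_n,\lfloor y_n\rfloor)$ are $M$-exposed for a fixed $M$. A limit $v$ along them has (CP), and $v\not\equiv0$ because $u(t_n,y_n)\ge\delta$.

Moreover $\sup v<1$. Otherwise translates of $v$ would converge to $1$, so at some time $v$ would exceed $\theta$ on a closed ball of radius $\rho$. By (12), $\tau(y_n)-t_n$ would then be bounded above, contrary to (14).

*Varying $(t,y)$.* If $(t_n+t,y_n+y)\in S$, then
$$p_n\cdot y\le(1+2\kappa_nt_n)t+\kappa_nt^2+\frac{|y|^2}{2n}+1.$$
Hence $\{v>\delta\}\subset\{p\cdot x\le at+C\}$. If $p=0$, then (CP) with $\tilde v=0$ gives $v\equiv0$, which is false. So put $e=p/|p|$. Since $a/|p|\ge c^*(e)$,
$$\{v>\delta,\ t\le0\}\subset\{x\cdot e\le c^*(e)t+C\}.$$

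*Sliding.* Let $\phi^\sigma=\phi_e(\cdot+\sigma,\cdot)$. By the last inclusion and (CP), $\phi^\sigma\ge v$ for large $\sigma$. As $v\not\equiv0$, there is a least such $\sigma$.

For this $\sigma$, the infimum of $\phi^\sigma-v$ on $\{v>\delta\}$ is zero. Otherwise $[\phi^{\sigma'}]\ge[v]$ for some $\sigma'<\sigma$, and (CP) would contradict minimality. Along a minimizing sequence, $x\cdot e-c^*(e)t$ is bounded, because $\delta<v\le\sup v<1$ there. Translating along this sequence, we obtain a time shift of $\phi_e$ that touches a limit of translates of $v$ from above. The two are equal, which contradicts $\sup v<1$. ∎

### Consequences

By Proposition 3.2 and (11), every $(t_0,x_0)$ with $t_0\le\tau(x_0)+M$ is $(M+C)$-exposed. Since $\omega\ge0$, Lemma 3.1 at $(\tau(x),\lfloor x\rfloor)$ gives
$$u(t,x)\le Ce^{\mu(t-\tau(x))}\qquad(0<t\le\tau(x)).$$
Together with (10), this shows that a limit $v$ along $(t_n,x_n)$ is nontrivial exactly when $t_n-\tau(x_n)$ is bounded. In particular, **every nontrivial limit has (CP)**.

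For a nontrivial limit, set $\tau_v(x)=\limsup_n(\tau(x_n+x)-t_n)$. This function satisfies (11), and, uniformly,
$$v\to1\ \text{ as }t-\tau_v(x)\to+\infty,\qquad v\to0\ \text{ as }t-\tau_v(x)\to-\infty. \tag{15}$$

## 4. Comparison with a dilation

A contraction by the factor $1-\varepsilon$ about $(0,y)$ moves $(t,x)$ by $-\varepsilon(t,x-y)$. We replace the spatial displacement by a lattice vector $k$, and penalize the difference. Let $K=1+L^2/2$.

**Proposition 4.1.** *For every $\eta\in(0,1)$ there are $\kappa\in(0,\eta)$ and $m\ge2$ with the following property. For $0<\varepsilon\le1/m$ and $y\in U$, set*
$$\Psi(t,x,k)=\frac{|k+\varepsilon(x-y)|^2}{2m}+Km+\kappa\varepsilon|x-y|-(1-\eta)\varepsilon t+\frac t{1+t}.$$
*Then, for all $t>0$, $x\in\mathbb R^N$, $k\in\mathbb Z^N$ and $\sigma\ge\Psi(t,x,k)$,*
$$[u](t+\sigma,x+k)\ge[u](t,x). \tag{16}$$

Note that $t+\sigma\ge t/2+m$, so the left side is defined.

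The plan is as follows. Near a first failure, the freedom to vary $k$ forces $u$ to look like a pulsating front. Along that front $\Psi$ increases with time, so in the past (16) held there with a strictly smaller shift. The barrier carries this gain forward to the failure point.

*Proof.* Suppose the statement fails for some $\eta$. For large $n$, take $\kappa_n=1/n$ and $m_n=n+LC_{\kappa_n/L}$, with the constant from (4). There are $\varepsilon_n\le1/m_n$ and $y_n\in U$ for which (16) fails. Write $\Psi_n$ for the corresponding function.

Let $t_n^*$ be the infimum of the times $t$ at which (16) fails. Choose a failing quadruple $(t_n,x_n,k_n,\sigma_n)$ with $t_n<t_n^*+1/n$. Then (16) holds for $0<t\le t_n-1/n$, whereas
$$u(t_n,x_n)>\delta,\qquad u(t_n+\sigma_n,x_n+k_n)<\min\{u(t_n,x_n),1-\delta\}. \tag{17}$$
By (10),
$$t_n+\sigma_n-\tau(x_n+k_n)\le C. \tag{18}$$
Put $p_n=(k_n+\varepsilon_n(x_n-y_n))/m_n$.

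**Step 1: $t_n\to\infty$.** Otherwise $d(x_n,U)$ is bounded along a subsequence, by (13). We have
$$x_n+k_n=(1-\varepsilon_n)x_n+\varepsilon_ny_n+m_np_n.$$
So (4) and (12) give
$$\tau(x_n+k_n)\le Lm_n|p_n|+\kappa_n\varepsilon_n|x_n-y_n|+LC_{\kappa_n/L}+O(1).$$
On the other hand, $|p_n|^2/2+K\ge L|p_n|+1$, so
$$t_n+\sigma_n\ge Lm_n|p_n|+m_n+\kappa_n\varepsilon_n|x_n-y_n|.$$
The left side of (18) is therefore at least $n-O(1)$, a contradiction.

**Step 2: passing to the limit.** Let $b_n=x_n-\lfloor x_n\rfloor\to b$, and define
$$u_n(t,x)=u(t_n+t,\lfloor x_n\rfloor+x),\qquad\tilde u_n(t,x)=u_n(t+\sigma_n,x+k_n).$$
These converge to entire solutions $v$ and $\tilde v$.

Apply (16) at $(t_n-1/n,x_n)$ with $k=k_n$ and $\sigma=\sigma_n+1/n$. This is allowed because $\partial_t\Psi_n\ge-1$. With (17), it gives $u(t_n-1/n,x_n)<1-\delta$. Hence $\delta\le v(0,b)\le1-\delta$. So $v$ is nontrivial and has (CP), and the points $(t_n,\lfloor x_n\rfloor)$ are $M_0$-exposed for a fixed $M_0$.

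Put $\varepsilon_n'=(1+t_n)^{-2}$ and $x'=x-b_n$. For $j\in\mathbb Z^N$ define
$$s_n(t,x,j)=p_n\cdot(j+\varepsilon_nx')+\frac{|j+\varepsilon_nx'|^2}{2m_n}+\kappa_n\varepsilon_n|x'|-(1-\eta)\varepsilon_nt+\varepsilon_n't.$$
Expanding the square and using the concavity of $t/(1+t)$, we get
$$\Psi_n(t_n+t,\lfloor x_n\rfloor+x,k_n+j)\le\sigma_n+s_n(t,x,j).$$
Therefore
$$[\tilde u_n](t+s,x+j)\ge[u_n](t,x)\qquad\text{if }-t_n<t\le-\tfrac1n,\quad s\ge s_n(t,x,j). \tag{19}$$

We claim that $p_n$ is bounded. By (CP), applied with the zero solution, there is a point $(t,x)$ with $t<0$ and $v(t,x)>\delta$. If $|p_n|\to\infty$, then along a subsequence some signed coordinate vector $j$ satisfies $p_n\cdot j\le-|p_n|/\sqrt N$. Thus $s_n(t,x,j)\to-\infty$. But (19) and Proposition 3.2 give
$$\tau(x_n+k_n)\le t_n+\sigma_n+s_n(t,x,j)+C,$$
contrary to (18). So we may assume $p_n\to p$.

**Step 3: the limit is a pulsating front.** Since $s_n(t,x,j)\to p\cdot j$, we obtain from (19), (CP) and continuity that
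$$\tilde v(t+s,x+j)\ge v(t,x)\qquad\text{everywhere, for }s\ge p\cdot j.$$
In particular $\tilde v\ge v$. By (17), $\tilde v(0,b)\le v(0,b)$, so $\tilde v\equiv v$. Using $j$ and $-j$, and then $j=0$, we find
$$v(t+p\cdot j,x+j)=v(t,x),\qquad\partial_tv\ge0.$$
By (15), $v\to0$ as $t\to-\infty$, uniformly on a cell. The strong maximum principle for $\partial_tv$ therefore gives $\partial_tv>0$. Also, there is $M\ge0$ such that
$$v(t,x)>\delta/2\quad\Longrightarrow\quad p\cdot(x-b)\le t+M. \tag{20}$$

**Step 4: the contradiction.** Put $\gamma_n=\varepsilon_n+\varepsilon_n'\to0$ and $T=(M+2)/\eta$. For $-t_n/2\le t\le0$, define
$$w_n=\big(u_n(t,x)-\tilde u_n(t-\gamma_n,x)\big)^+,\qquad F_n=\big([u_n](t,x)-[\tilde u_n](t-\gamma_n,x)\big)^+.$$
For large $n$, these expressions involve $u$ only at times at least $1$. By (7), $\mathcal Lw_n\le\ell F_n$ on $\{w_n>0\}$.

The function $F_n$ vanishes unless $u_n>\delta$, so it is supported in $D_{M_0}$. For $t\le-T$, (19) and the bound on $\partial_tu$ give
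$$F_n\le C\big(s_n(t,x,0)+\gamma_n\big)^+\le C\gamma_n(1+|X|)^2. \tag{21}$$

Fix $r>0$, and let $n$ be large. At points where $|X|\le r$, $t\le-T$ and $u_n>\delta$, (20) applies and yields
$$\begin{aligned}s_n(t,x,0)&=\varepsilon_n\big(p\cdot(x-b)-(1-\eta)t+o(1)\big)+\varepsilon_n't\\&\le\varepsilon_n(\eta t+M+1)+\varepsilon_n't\le-\gamma_n.\end{aligned}$$
Thus $F_n=0$ on $\{|X|\le r,\ t\le-T\}$. By (21) and Lemma 2.1,
$$F_n\le C\gamma_n\Big(\sup_{r'\ge r}(1+r')^2e^{-\mu r'}\Big)h\qquad(-t_n/2\le t\le-T),$$
with $C$ independent of $r$. Since $r$ is arbitrary, $F_n\le o(\gamma_n)h$ uniformly on this time interval.

Lemma 3.1 gives $w_n\le u_n\le Ch$. Applying (9) from time $-t_n/2$, we obtain
$$w_n(-T,\cdot)\le\big(o(\gamma_n)+Ce^{-\mu(t_n/2-T)}\big)h(-T,\cdot)=o(\gamma_n)\,h(-T,\cdot),$$
because $\gamma_n\ge(1+t_n)^{-2}$. On $[-T,0]$ we use $\mathcal Lw_n\le\ell w_n$ and compare with a multiple of $e^{\ell t}h$. This gives $w_n(0,b_n)=o(\gamma_n)$.

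However, by (17),
$$w_n(0,b_n)\ge\tilde u_n(0,b_n)-\tilde u_n(-\gamma_n,b_n)=\gamma_n\big(\partial_tv(0,b)+o(1)\big).$$
This contradicts $\partial_tv(0,b)>0$. ∎

## 5. Proofs of Theorems 1 and 3

Sliding removes the additive constants in Proposition 4.1.

**Lemma 5.1.** *Let $v$ be a nontrivial limit along $(t_n,x_n)$. Suppose $y_n\in U$ and $(x_n-y_n)/t_n\to z\in\partial W$. Then (3) holds.*

*Proof.* By (15), there is $C_0$ such that $v(t,x)>1/2$ when $t=\tau_v(x)+C_0$. Fix such a point and $r>0$. Apply Proposition 4.1 at $(t_n+t,x_n+x)$ with $y=y_n$, $\varepsilon=r/t_n$ and $k=\lfloor-rz\rfloor$. The limit of $\Psi$ is less than
$$\sigma:=C(\eta)-(1-\eta-\eta|z|)r,$$
where $C(\eta)$ does not depend on $x$ or $r$. Hence $v(t+\sigma,x+k)\ge1/2$. Using (15) and renaming $\eta$, we obtain for every $\eta>0$
$$\tau_v(x-rz)\le\tau_v(x)-(1-\eta)r+C(\eta)\qquad(x\in\mathbb R^N,\ r>0).$$

Now let $k\in\mathbb Z^N$ be arbitrary and $j\in\mathbb N$. Use this estimate with $jr$ in place of $r$, and then use (11) between $x-jrz$ and $x+jk$:
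$$\tau_v(x+jk)-\tau_v(x)\le j\big((1+\eta)G(k+rz)-(1-\eta)r\big)+C(\eta).$$
Let $j\to\infty$, then $\eta\to0$, then $r\to\infty$. This gives
$$\limsup_{j\to\infty}\ \sup_x\frac{\tau_v(x+jk)-\tau_v(x)}j\le G_z(k). \tag{22}$$

Let $\sigma_*$ be the least number such that $v(\cdot+\sigma,\cdot+k)\ge v$ for all $\sigma\ge\sigma_*$. It is finite, by (11), (15) and (CP). By minimality and (CP), there are $\sigma_i\uparrow\sigma_*$ and points $X_i=(s_i,a_i)$ with
$$[v](X_i+(\sigma_i,k))<[v](X_i).$$
Writing $Y=(\sigma_*,k)$, we get
$$\delta<v(X_i)\le v(X_i+Y)\le\min\{v(X_i),1-\delta\}+o(1).$$
A limit $v'$ of the translates of $v$ by $(s_i,\lfloor a_i\rfloor)$ thus satisfies $v'(\cdot+Y)\ge v'$, with contact at a value in $[\delta,1-\delta]$. Hence $v'(\cdot+Y)\equiv v'$.

So for each $j\ge0$, $v(X_i+jY)$ converges to that value. By (15),
$$|s_i+j\sigma_*-\tau_v(a_i+jk)|\le C$$
for large $i$, with $C$ independent of $j$. Therefore $j\sigma_*\le\sup_x(\tau_v(x+jk)-\tau_v(x))+2C$. By (22), $\sigma_*\le G_z(k)$. ∎

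The next lemma locates the transition zone. It is close to results in [R1, GHR2], and we include a proof that covers our hypotheses.

**Lemma 5.2.** *Suppose that $U=\{0\}$ or that $\partial W$ is everywhere differentiable. Let $v$ be a nontrivial limit along $(t_n,x_n)$, and let $y_n$ minimize $G(x_n-\cdot)$ on $U$. Then $G(x_n-y_n)/t_n\to1$.*

*Proof.* By (13), we may assume $(x_n-y_n)/t_n\to z$. Both $t_n-\tau(x_n)$ and $\tau(y_n)$ are bounded, so (11) gives $G(z)\ge1$. Choose $e$ with $z\cdot e=c^*(e)G(z)$. It remains to prove $z\cdot e\le c^*(e)$.

*The support lies asymptotically in a half-space.* Let $a$ be a subsequential limit of points of $(U-y_n)/t_n$. We claim $a\cdot e\le0$. This is clear if $U=\{0\}$. Otherwise, (4) shows that $\varepsilon a$ is also such a limit for $0<\varepsilon<1$. Minimality of $y_n$ gives $G(z-\varepsilon a)\ge G(z)$, and the claim follows from $\nabla G(z)=e/c^*(e)$.

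Thus for each $M$ there are $b_n\in\mathbb Z^N$, with $b_n=y_n+o(t_n)$, such that $u_0\le\mathbf 1_{\{(x-b_n)\cdot e\le0\}}$ on $B_{Mt_n}(x_n)$. Let $\bar u$ be the solution with datum $\mathbf 1_{\{x\cdot e\le0\}}$. For large $M$, (8) gives
$$0<v(0,0)\le\liminf_n\bar u(t_n,x_n-b_n). \tag{23}$$

*A planar bound.* Fix $\beta>0$ and take $\lambda$ from (5). Put $\phi=\phi_e((1+\beta)t+\sigma,x)$ and $E=E_{\lambda e}$. Where $\phi+E<1$, (6) gives
$$(\partial_t-\mathcal A)(\phi+E)-f(x,\phi+E)\ge\frac\beta{1+\beta}\partial_t\phi-\ell\big([\phi+E]-[\phi]\big).$$
The last term vanishes where $\phi\ge1-\delta$. Elsewhere in $\{t\ge0\}$ we have $x\cdot e\ge c^*(e)(t+\sigma)-C$, so $E\le Ce^{-\lambda c^*(e)\sigma}$. For large $\sigma$, the last term therefore vanishes where $\phi\le\delta/2$. It is dominated by the first term where $\delta/2\le\phi\le1-\delta$, since $\partial_t\phi$ has a positive lower bound there.

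Also $E(0,x)\ge1$ when $x\cdot e\le0$. Hence $\bar u\le\min\{1,\phi+E\}$. Now (23) forces $z\cdot e\le(1+\beta)c^*(e)$, and $\beta$ is arbitrary. ∎

**Proof of Theorems 1 and 3.** Lemmas 5.1 and 5.2 give (3) with $z=\lim(x_n-y_n)/t_n\in\partial W$. For Theorem 1 we have $y_n=0$.

Suppose $\Sigma_z=\{p\}$ with $p=\nu/c^*(\nu)$. Applying (3) to $k$ and $-k$ gives $v(t+p\cdot k,x+k)=v(t,x)$. Hence
$$V(x,s)=v\big((x\cdot\nu-s)/c^*(\nu),\,x\big)$$
is periodic in $x$. By (15), it tends uniformly to $1$ and $0$ as $s\to-\infty$ and $s\to+\infty$. So $v$ is a pulsating front with direction $\nu$ and speed $c^*(\nu)$. By (Q1), it is a time shift of $\phi_\nu$. This proves Theorem 3.

Every element of $\Omega(u)$ has the form $v(0,\cdot+y)$ for a limit $v$, so the inclusions "$\subset$" in Theorem 1 follow. Conversely, a limit along $x_n=\lfloor nz\rfloor$, $t_n=\tau(x_n)$ is nontrivial, hence a shift of $\phi_\nu$. Adding constants to $t_n$ and $x_n$ gives all its profiles. The times $2t_n$ and $t_n/2$ give $1$ and $0$. Finally, every unit vector is an outer normal of the bounded convex set $W$, which gives (2). ∎

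### The Hamel–Rossi conjecture

For a closed set $U$ and $w\notin U$, the *opening* of [HR] is
$$\mathcal O(w)=\sup\frac{w-a}{|w-a|}\cdot\frac{y-a}{|y-a|}.$$
The supremum runs over the points $a\in U$ nearest to $w$ and over $y\in U\setminus\{a\}$.

**Corollary 5.3.** *Let $\partial_tu=\Delta u+f(u)$ satisfy (B) or (P), with planar front profile $\psi$ of speed $c^*$. Let $u_0=\mathbf 1_V$, where $V\ne\emptyset$ is at finite Hausdorff distance from $\{x:B_{\rho_0}(x)\subset V\}$. Assume that $U=\overline V$ satisfies $\limsup_{d(w,U)\to\infty}\mathcal O(w)\le0$, as every convex set does. Then each element of $\Omega(u)$ is $0$, $1$, or $\psi(x\cdot e+s)$ for some $e$ and $s$.*

*Proof.* Here $W$ is a ball, and $u\to1$ uniformly on $U$ by (Q3). By Theorem 3 it suffices to check (4). Let $x,y\in U$ and $w=(1-\varepsilon)x+\varepsilon y$. Let $a\in U$ be nearest to $w$, and put $d=|w-a|$. Given $\kappa\in(0,\frac12)$, we have $\mathcal O(w)\le\kappa$ once $d$ is large. Then
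$$d=\frac{w-a}d\cdot(w-a)\le\kappa\big((1-\varepsilon)|x-a|+\varepsilon|y-a|\big)\le\kappa\big(d+2\varepsilon|x-y|\big).$$
So $d\le4\kappa\varepsilon|x-y|$, and (4) follows. ∎

## 6. Corners: proof of Theorem 2

If $p$ lies in the convex hull of $\Sigma_z$, then $p\cdot z=1$ and $p/H(p)\in\Sigma$. Since $G(z)=1$, we get $H(p)\ge1$, with equality only if $p\in\Sigma_z$. So we can choose $\bar p$ in the convex hull with $H(\bar p)>1$. In case (b), take $\bar p=(p_0+p_1)/2$.

**Construction of the limit.** The first assertion of Theorem 1 gives $\tau(x)=G(x)+o(|x|)$. Let $x_n$ minimize
$$\tau(x)-\bar p\cdot x+|x-nz|^2/n$$
over $\mathbb Z^N$. We have $G(x)\ge\bar p\cdot x$, with equality at $nz$. Hence $x_n=nz+o(n)$ and $t_n:=\tau(x_n)=n+o(n)$. Let $v$ be a limit along $(t_n,x_n)$. It is nontrivial, and minimality gives
$$\tau_v(0)=0,\qquad\tau_v(x)\ge\bar p\cdot x-C. \tag{24}$$
By (3), (11) and (15),
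$$\tau_v(x+x')\le\tau_v(x)+G_z(x')+C\qquad(x,x'\in\mathbb R^N). \tag{25}$$

**(a)** Since $v$ is nontrivial, $0<v<1$. Suppose $v(0,\cdot)=\phi_e(s,\cdot+y)$. Then $\tau_v$ is bounded above on $\{x\cdot e\le0\}$. By (24), $\bar p$ is a positive multiple of $e$.

Write $x=x^\perp+(\bar p\cdot x)z$, so that $x^\perp\cdot e=0$. We have $G_z(rz)=r$ for every real $r$, so (25) gives $\tau_v(x)\le\bar p\cdot x+C$. By Lemma 2.2, $v\equiv1$, a contradiction. Thus $v(0,\cdot)$ is the required function.

**(b)** Put $d=p_1-p_0$, $b=d/|d|^2$ and $g(s)=\tau_v(sb)-s\,p_0\cdot b$. Since $G_z(x)=p_0\cdot x+(d\cdot x)^+$, (24) and (25) give
$$\tau_v(x)=p_0\cdot x+g(d\cdot x)+O(1),$$
$$g(s+s')\le g(s)+(s')^++C,\qquad g(s)\ge s/2-C.$$
For any $r_i\to\infty$, a subsequence of $g(r_i\,\cdot)/r_i$ therefore converges locally uniformly. Its limit $g_\infty$ is nondecreasing and $1$-Lipschitz, with $g_\infty(0)=0$ and $g_\infty(s)\ge s/2$. It suffices to show that $g_\infty(s)=s^+$.

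We claim that if $\chi\in C^1$ and $g_\infty-\chi$ has a local maximum at $s_0$, then $a:=\chi'(s_0)\notin(0,1)$. Adding a quadratic to $\chi$, we may assume that the maximum is strict. Choose $s_i$ to maximize $g(s)-r_i\chi(s/r_i)$ to within $1$, among $s$ with $s/r_i$ in a small fixed neighbourhood of $s_0$. Then $s_i/r_i\to s_0$ and
$$g(s_i+s)-g(s_i)\le as+1+o(1),$$
locally uniformly in $s$. By (15), a limit of the translates of $v$ by $(\tau_v(s_ib),\lfloor s_ib\rfloor)$ is not identically $1$, and it tends to $1$ as $t-(p_0+ad)\cdot x\to\infty$. If $0<a<1$, then $H(p_0+ad)>1$, contrary to Lemma 2.2. This proves the claim.

At a point of differentiability, $g_\infty$ can be touched from above by a $C^1$ function. So $g_\infty'\in\{0,1\}$ wherever it exists. If $g_\infty'(s_1)=1$ and $g_\infty'(s_2)=0$ with $s_1<s_2$, then $g_\infty(s)-s/2$ has an interior maximum on $[s_1,s_2]$, which the claim excludes. Hence $g_\infty$ is convex with slopes in $\{0,1\}$. Together with $g_\infty(0)=0$ and $g_\infty(s)\ge s/2$, this forces $g_\infty(s)=s^+$. ∎
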